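\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{An infinite simple K\"ahler group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is
infinite and simple. The group is $R^\times/\{\pm1\}$ for a finitely presented
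simple algebra $R$ over $\F_3$. We show that certain quotients of surface braid
groups are Steinberg groups, and that the relations of the coefficient ring can
be imposed by degenerating the surface. The algebra comes from the boundary
action of a hyperbolic quotient of a lattice in $\mathrm{PU}(2,1)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the fundamental group of a compact K\"ahler manifold
can be infinite and simple.

A group is called {\em projective} if it is the fundamental group of a smooth
complex projective variety. By a theorem of Serre, all finite groups are
projective. The classical infinite examples are linear, so they have many finite
quotients. Toledo \cite{To} found projective groups which are not residually
finite. Recently Hu and Wu \cite{HW}, answering a question of Koll\'ar, found
infinite projective groups with no non-trivial finite quotient. To our knowledge
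this is the closest earlier result. Their argument concerns subgroups of finite
index, and the existence of an infinite simple projective, or K\"ahler, group
has remained open.

\begin{thm}\label{T:main}
There is a smooth complex projective surface whose fundamental group is infinite
and simple.
\end{thm}

The difficulty is that one cannot add relations to a projective group at will.
What one can do is to kill loops at infinity in a quasi-projective variety. We
therefore use a projective group $\Gamma$ only as a source of {\em coefficients}.
The braid group of a curve has a quotient resembling a group of matrices over
$\F_3[\Gamma]$, and loops at infinity in a family of curves impose relations on
this ring. Here are the conditions under which we can identify the outcome.

\begin{defn}\label{D:main}
Let $L$ be the Leavitt algebra of type $(1,2)$ over $\F_3$. An $\F_3$-algebra $R$
is {\bf admissible} if it has the form $R_0\otimes L$, is purely infinite simple,
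and has $K_0(R)=K_1(R)=K_2(R)=0$.

Let $Y$ be a smooth projective variety, $\Gamma=\pi_1Y$, and
$\varphi\colon\Gamma\to R^\times$ a homomorphism. A morphism $C\to Y$ from a
smooth projective curve is a {\bf trivial curve} if $\varphi$ is trivial on
$\pi_1C$. We say that $\varphi$ is {\bf chained} if every element of $\Gamma$ is
represented by a concatenation of images of paths on trivial curves. A finitely
generated subgroup $A$ of $\pm\Gamma\subset\F_3[\Gamma]^\times$ is
{\bf square-zero} if $\varphi\big((1-a)(1-a')\big)=0$ for all $a,a'\in A$. We call
these products $(1-a)(1-a')$ the {\bf relations of} $A$.
\end{defn}

\begin{thm}\label{T:geometry}
Assume that $H_1(Y,\Z)$ is finite, that $R$ is admissible, and that
\begin{itemize}
\item[$\mathbf{a.}$] $\varphi$ is chained,
\item[$\mathbf{b.}$] the map $\F_3[\Gamma]\to R\times R^{\op}$,
$g\mapsto(\varphi(g),\varphi(g)^{-1})$, is onto, and its kernel is generated by
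the relations of finitely many square-zero subgroups.
\end{itemize}
Then $R^\times/\{\pm1\}$ is the fundamental group of a smooth projective surface.
\end{thm}

\begin{thm}\label{T:ring}
There are $Y$, $R$ and $\varphi$ as in Theorem \ref{T:geometry} such that the
center of $R$ is $\F_3$.
\end{thm}

Theorem \ref{T:main} follows, because the unit group of an admissible ring is
infinite and simple modulo its center (Proposition \ref{P:admissible}). That
proposition also identifies $R^\times$ with a Steinberg group. So our simple group
has property (T) by \cite{EJ}, and its Schur multiplier is $\Z/2$. In particular
its second real cohomology vanishes, contrary to the Carlson--Toledo conjecture.

Several of the ideas have a history. Chains of curves with finite monodromy go
back to Nori and to Bogomolov and Katzarkov \cite{BK}. Quotients of ball lattices
by subgroups of geodesic curves appear in \cite{Ka}. Our finite presentation of
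$R$ adapts the contraction arguments of \cite{Ne,BBMZ}. For the Leavitt algebra
over $\F_2$, unstable Steinberg groups were determined by Khanh \cite{Kh}.

After fixing notation, we gather general tools in Section \ref{S:facts}. Section
\ref{S:braids} relates surface braid groups to Steinberg groups. In Section
\ref{S:tails} we build the family of curves, and in Section \ref{S:geometry} we
prove Theorem \ref{T:geometry}. Section \ref{S:ring}, which is independent of
these three, proves Theorem \ref{T:ring}. The Appendix contains the algebra of
Steinberg groups.

\section{Notation and conventions}

Varieties are complex and connected. We write $\F=\F_3$ and
$[x,y]=xyx^{-1}y^{-1}$. Group rings carry the involution $g^*=g^{-1}$. We write
$E_n(R)$ and $\St_n(R)$ for the elementary and Steinberg groups, and $x_{ij}(r)$
for their generators. Locally constant functions $X\to T$ form $C(X,T)$, and
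$C(X)=C(X,\F)$.

The algebra $L$ has generators $s_0,s_1,s_0^*,s_1^*$ and relations
$s_i^*s_j=\delta_{ij}$, $s_0s_0^*+s_1s_1^*=1$. It has center $\F$, and
$L\cong M_n(L)$ for all $n$. A ring is {\em purely infinite simple} if it is not a
division ring and for every $a\neq0$ there are $x,y$ with $xay=1$. The algebra $L$
is such a ring, and all its $K$-groups vanish \cite{ABC}. So $L$ is admissible.

On a surface with marked points, an {\em arc} is an embedded path which joins two
marked points and avoids the others. Its half twist is $\sigma_a$. The Dehn twist
about a circle $\eta$ is $T_\eta$.

\section{Some general facts}\label{S:facts}

\subsection{Killing loops at infinity}
Let $U$ be a smooth quasi-projective variety. A loop in $U$ is {\em local} if it
is freely homotopic to the image of a circle under a holomorphic map from a
punctured disc to $U$ which is meromorphic at the puncture. Positive powers of
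local loops are local.

\begin{lem}\label{L:local}
Let $\rho$ be a homomorphism on $\pi_1U$ under which every local loop has finite
order. Let $G$ be the quotient of $\pi_1U$ by the local loops in $\ker\rho$. Then
$G$ is the fundamental group of a smooth projective surface.
\end{lem}

\begin{proof}
Let $\bar U$ be a projective compactification with simple normal crossing
boundary. The meridians of the boundary have finite order in $G$. So the
$G$-cover $\tilde U$ of $U$ extends to a normal branched cover of $\bar U$, on
which $G$ acts properly and faithfully. Let $V$ be its functorial resolution. The
group $\pi_1\tilde U$ is normally generated by lifts of local loops, and these
bound discs in $V$. Hence $V$ is simply connected.

The rest is standard (compare \cite{HW}). The group $G$ acts on the simply
connected manifold $\PP(T_V^{\oplus3}\oplus\mathcal O^{\oplus3})$, freely outside
codimension $3$, and the quotient is projective. A general two-dimensional linear
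section lies in the free part. It has fundamental group $G$ by the Lefschetz
theorem for quasi-projective varieties \cite{GM}.
\end{proof}

\subsection{Braids in a disc}
Let $\Delta$ be a disc with an odd number $m\geq5$ of marked points. Let
$V_\Delta$ be the first homology of the punctured disc, with coefficients in the
rank one $\F$-local system with monodromy $-1$ around each point. It is a
symplectic space of dimension $m-1$. The next result goes back to Assion and
Wajnryb \cite{As,Waj}; for this form see \cite{BMP,BH}.

\begin{thm}\label{T:disc}
The braid group of $\Delta$ maps onto $\Sp(V_\Delta)$. The kernel is generated by
the cubes of half twists and the squares of Dehn twists about circles enclosing
three or five points.
\end{thm}

\subsection{Steinberg groups}
The following two statements are proved in the Appendix.

\begin{lem}\label{L:blocks}
Let $R$ be a ring and $n=n_1+\dots+n_k$, with $k\geq6$. Let $y_{ij}$, $i\neq j$, be
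homomorphisms from the additive groups of $n_i\times n_j$ matrices over $R$ to a
group $G$. Assume that $[y_{ij}(A),y_{jl}(B)]=y_{il}(AB)$ for $i\neq l$, and that
$[y_{ij}(A),y_{lm}(B)]=1$ for $j\neq l$, $i\neq m$. Then the $y_{ij}$ extend to a
homomorphism from $\St_n(R)$ onto the subgroup they generate.
\end{lem}

\begin{prop}\label{P:admissible}
Let $R$ be admissible and $n\geq6$. Then
$\St_n(R)=E_n(R)=\GL_n(R)\cong R^\times$, and every proper normal subgroup of this
group is central.
\end{prop}

\section{Surface braid groups and Steinberg groups}\label{S:braids}

Let $\Sigma$ be a closed oriented surface of genus at least $2$. Fix a
triangulation with a large even number of vertices. Inside the $i$-th triangle
choose a small disc, the $i$-th {\em patch}, containing three points joined in a
chain by arcs $e_i,f_i$. We mark these points and the vertices, an even number in
all. Let $\Sigma^\circ$ be the complement of the marked points and $\Sigma'$ the
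complement of the patches. The edges and the arcs $e_i,f_i$ are the {\em basic
arcs}. They fall into {\em blocks}: each pair $\{e_i,f_i\}$ is a block, and the
edges form one more block.

Let $\B$ be the braid group of the marked points in $\Sigma$, and $\B'$ that of
the vertices in $\Sigma'$. The half twists generate the kernel $\B_0$ of
$\B\to H_1(\Sigma,\Z)$. Let $\Sg$ be the quotient of $\B_0$ by all cubes of half
twists and all squares of twists about discs with three or five marked points.
Every mapping class of the marked surface acts on $\Sg$. By Theorem \ref{T:disc},
{\em an identity between braids supported in a disc $\Delta$ can be checked in
$\Sp(V_\Delta)$}. Here we tacitly enlarge $\Delta$ to contain an odd number, at
least five, of marked points.

A {\em sign character} is a homomorphism $\kappa\colon\pi_1\Sigma^\circ\to\{\pm1\}$
equal to $-1$ around each marked point. Fix one. Then each loop in $\Sigma^\circ$
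has a {\em holonomy} in $\pm\pi_1\Sigma$, and we get a covering $\hat\Sigma$ of
$\Sigma^\circ$ with this group. Put $\Lambda=\F[\pi_1\Sigma]$, and let $H$ be the
right $\Lambda$-module $H_1(\Sigma^\circ,\Lambda)$, twisted by the holonomy. It
has an intersection form, with
$$\ip{x\lambda,y\mu}=\lambda^*\ip{x,y}\mu,\qquad \ip{y,x}=-\ip{x,y}^*.$$
If a circle $\eta$ has holonomy $1$, then $T_\eta$ acts by
$x\mapsto x+\eta\ip{\eta,x}$. If it has holonomy $-1$, then $T_\eta^2$ acts
trivially. Thus $\Sg$ acts on $H$, up to sign.

A {\em vector} of an arc is a lift to $\hat\Sigma$ of the oriented circle around
it. We choose one for each arc and denote it, and its class in $H$, by the same
letter. Since $2$ is invertible, the punctures have no local homology. So $H$ is
also the locally finite homology, in which the vector of an arc is $\pm2$ times
the arc. Join each patch to a vertex of its triangle by an arc. This gives a cell
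decomposition in which each $2$-cell has the new arc in its boundary with
coefficient $\pm2$. Hence $H$ is free on the basic arcs, and there is no homology
in other degrees. By Poincar\'e duality the form is unimodular. Distinct blocks
are orthogonal. Let $n$ be the rank of $H$, and $H'$ the span of the edges.

Let $a,b$ be disjoint arcs, and $\gamma$ an embedded path in $\Sigma^\circ$ joining
the circles around them from outside. Let $\eta$ be the circle around
$a\cup\gamma\cup b$, and put
$$X(a,\gamma,b)=T_\eta\,\sigma_a^{-2}\sigma_b^{-2}\in\Sg.$$
Here are the two results of this section.

\begin{lem}\label{L:E}
The element $X(a,\gamma,b)$ is the same for all $\gamma$ which lift to a path from
the vector $a$ to the vector $b$. Call it $E(a,b)$. There is a homomorphism
$E_{ab}\colon(\Lambda,+)\to\Sg$ with $E_{ab}(g)=E(ag,b)$ for $g\in\pm\pi_1\Sigma$.
We have $E_{ab}(\lambda)=E_{ba}(\lambda^*)$, and this element acts on $H$ by
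\begin{equation}\label{E:action}
x\mapsto x+a\lambda\ip{b,x}+b\lambda^*\ip{a,x}.
\end{equation}
Suppose that $a$, $b\cup c$ and $d$ are pairwise disjoint, and that $b,c$ are
equal, disjoint, or meet in one endpoint. Then
\begin{equation}\label{E:comm}
[E_{ab}(\lambda),E_{cd}(\mu)]=E_{ad}\big(\lambda\ip{b,c}\mu\big).
\end{equation}
\end{lem}

\begin{prop}\label{P:braids}
Let $S$ be a quotient of $\Sg$, and
$I=\{\lambda\in\Lambda : E_{ab}(\lambda)=1\text{ in }S\}$.
\begin{itemize}
\item[$\mathbf{i.}$] $I$ is a two-sided ideal with $I^*=I$, independent of $a$
and $b$.
\item[$\mathbf{ii.}$] Let $\beta\in\B_0$ come from $\B'$, and let it act on $H$ with
the sign for which $\beta e_1=e_1$. If $\beta=1$ in $S$, then
$\ip{\beta x-x,y}\in I$ for all $x,y\in H'$.
\item[$\mathbf{iii.}$] Assume that $\Lambda/I=R\times R^{\op}$, with the involution
exchanging the factors. Then there is a surjection $\psi\colon\St_n(R)\to S$ such
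that $\psi(x_{ij}(r))$ is represented by a braid acting on $H\otimes_\Lambda R$ as
$x_{ij}(r)$.
\end{itemize}
\end{prop}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{L:E}]
If $\gamma$ joins the vectors $a,b$, then $\eta=a+b$ in $H$. This gives
\eqref{E:action} for $X(a,\gamma,b)$, with $\lambda=1$. Moving $\gamma$ across a
marked point changes the sign of its holonomy. It also inverts $X(a,\gamma,b)$, as
one sees in a disc with five points. Hence:
\begin{itemize}
\item[$(*)$] two paths with the same holonomy give the same element if they are
isotopic after forgetting the marked points outside $a\cup b$.
\end{itemize}

Next we show that $X'=X(a,\gamma',b)$ commutes with $X(a,\gamma,b)$, for any
$\gamma'$. Choose adjacent arcs $e,f$ disjoint from $a\cup\gamma'\cup b$. By $(*)$
we may drag $\gamma$ so that it passes next to $e\cup f$. In a disc with seven
points we then have
$$X(a,\gamma,b)^{\pm1}=[X(a,\gamma_1,e),X(f,\gamma_2,b)].$$
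The mapping class $X'$ fixes the four arcs and preserves holonomy. It becomes
trivial if we forget the endpoints of $b$, or those of $a$. By $(*)$ it commutes
with both entries of the commutator, as required. In other words,
$X(a,X'\gamma,b)=X(a,\gamma,b)$.

Now shrink $a$ and $b$ to points and forget the other marked points. The elements
$X'$ generate the kernel of the map from the pure braid group on two strands to
$\pi_1\Sigma\times\pi_1\Sigma$. This kernel is transitive on the embedded paths in
a given homotopy class. Together with $(*)$, this shows that $E(a,b)$ is well
defined.

The pure braid group of $k$ disjoint discs maps onto $(\pi_1\Sigma)^k$. So any $k$
disjoint discs, with prescribed lifts to the universal cover, lie in one disc with
a lift containing the prescribed ones. Therefore \eqref{E:comm}, for
$\lambda,\mu\in\pm\pi_1\Sigma$, can be checked in a disc, where it follows from
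\eqref{E:action}. In particular $E(a,b)$ commutes with $E(ag,e)$ and $E(f,b)$, and
hence with their commutator $E(ag,b)^{\pm1}$. Also $E(a,b)^3=1$ and
$E(-a,b)=E(a,b)^{-1}$. So $E_{ab}$ is well defined. Since $E_{ad}$ commutes with
$E_{ab}$ and $E_{cd}$, both sides of \eqref{E:comm} are biadditive.
\end{proof}

\begin{lem}\label{L:generate}
\begin{itemize}
\item[$\mathbf{i.}$] Let $e$ be $e_1$ or $f_1$, and let $\mathcal U\subset\Sg$ be
generated by the $E_{eh}(\lambda)$ with $h$ an edge. Then $\mathcal U$ contains
$E_{eh}(\lambda)$ for every arc $h$ in $\Sigma'$.
\item[$\mathbf{ii.}$] $\Sg$ is generated by the $E_{ab}(\lambda)$ with $a,b$ basic
arcs in different blocks.
\end{itemize}
\end{lem}

\begin{proof}
{\em Part} ($\mathbf{i}$). Suppose first that $h$ lies in a disc neighborhood of a
tree of edges. Its vector is a combination of the vectors of these edges. In a
disc, $E(e,h)$ is additive in $h$ up to powers of $\sigma_e$, and $\sigma_e^{\pm1}$
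is the commutator of $E(e,h_1)$ and $E(e,h_2)$ for adjacent edges $h_1,h_2$. So
the claim holds for such $h$.

The group $\B'$ is generated by the half twists of edges and by the braids which
move each vertex of an embedded cycle of edges one step along the cycle. These
generators and their inverses take every edge to an arc of the kind just
considered. So $\B'$ preserves $\mathcal U$, and it is transitive on arcs in
$\Sigma'$.

{\em Part} ($\mathbf{ii}$). We use the identity
$\sigma_h^{\pm1}=[E(e_j,h),E(f_j,h)]$, valid for $h$ disjoint from the $j$-th
patch and for vectors in a common disc. By ($\mathbf{i}$), the subgroup in
question contains the image of the group $\B_0'$ generated by the half twists in
$\Sigma'$. Let $\Delta_i$ be a disc neighborhood of the $i$-th triangle. The
vector of any arc in $\Delta_i$ is a combination of $e_i,f_i$ and the three edges.
So the subgroup also contains the image of the braid group $\B_i$ of $\Delta_i$.

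It remains to see that $\B_0'$ and the $\B_i$ generate a normal subgroup of $\B$,
for this must then be $\B_0$. We have $\B'/\B_0'=H_1(\Sigma',\Z)$, and the braids
supported outside $\Delta_i$ map onto this group. So $\B'$ is the product of
$\B_0'$ and the centralizer of $\B_i$, and it normalizes our subgroup. Finally,
$\B'$ and the $\B_i$ generate $\B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:braids}]
{\em Part} ($\mathbf{i}$). Write $I_{ab}$ for the set in question, so that
$I_{ba}=I_{ab}^*$. Each basic arc $b$ has a neighbor $c$ in its block with
$\ip{b,c}$ a unit. By \eqref{E:comm}, $I_{ab}\Lambda\subseteq I_{ad}$ for $a,b,d$ in
distinct blocks. Hence all these sets are equal to one ideal. Any pair of disjoint
arcs is carried to a basic pair by an element of $\B_0$.

{\em Part} ($\mathbf{ii}$). We may take $x,y$ to be edges. The element
$$w=[\beta,E(e_1,x)]=E(e_1,\beta x)\,E(e_1,x)^{-1}$$
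is trivial in $S$. By Lemma \ref{L:generate}, it is a product of elements
$E(e_1,h_i)$, where the $h_i$ are vectors of edges. Applying $w$ to $f_1$ shows
that $\sum h_i=\beta x-x$. By \eqref{E:comm},
$[w,E(y,e_2)]=E_{e_1e_2}(\ip{\beta x-x,y})$.

{\em Part} ($\mathbf{iii}$). For basic arcs in different blocks and $r\in R$, put
$Y_{ab}(r)=E_{ab}((r,0))\in S$. Consider $Y_{ab}(r)$ and $Y_{cd}(s)$. They commute if
the four blocks are distinct. They also commute if the only common block is that
of $a$ and $c$, or that of $b$ and $d$. Indeed, \eqref{E:comm} then involves a
product of elements from opposite factors of $R\times R^{\op}$. If both
coincidences occur, they still commute: write $Y_{ab}(r)$ as a commutator through
a new patch. If the only common block is that of $b$ and $c$, their commutator is
$Y_{ad}(r\ip{b,c}s)$.

Let $g_j$ be the Gram matrix of the $j$-th block, viewed over $R$. It is
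invertible. For a matrix $A$ indexed by the blocks $i\neq j$, put
$y_{ij}(A)=\prod_{a,b}Y_{ab}\big((Ag_j^{-1})_{ab}\big)$. These elements satisfy the
hypotheses of Lemma \ref{L:blocks}, and they act as block elementary matrices by
\eqref{E:action}. They generate $S$ by Lemma \ref{L:generate}, since
$E_{ab}((r,s))=Y_{ab}(r)Y_{ba}(s)$.
\end{proof}

\section{Interlude: degenerations with prescribed tails}\label{S:tails}

The relations of a square-zero subgroup will come from a subsurface which carries
that subgroup and has a {\em single} boundary circle. In this section we produce
such subsurfaces in an algebraic family.

\begin{prop}\label{P:family}
Let $\varphi$ be chained and let $A_1,\dots,A_k$ be square-zero subgroups. There
are a smooth surface $\mathcal C$, a flat projective morphism
$\mathcal C\to\mathbb A^1$ and a morphism $\mathcal C\to Y$ with the following
properties.
\begin{itemize}
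\item[$\mathbf{i.}$] The general fiber $\Sigma$ is connected of genus at least $2$,
and the singular fibers are irreducible with one node. The map
$\pi_1\Sigma\to\Gamma$ is onto, and its kernel is normally generated by the
vanishing cycles.
\item[$\mathbf{ii.}$] After a base change, there is a semistable model at $\infty$
with the following property. For each $i$, the vanishing circle of some node is
null-homotopic in $Y$ and bounds a subsurface $\Sigma_i\subset\Sigma$. Moreover
there is $\chi_i\colon\pi_1\Sigma_i\to\{\pm1\}$ such that the resulting image of
$\pi_1\Sigma_i$ in $\pm\Gamma$ is square-zero and contains a conjugate of $A_i$.
\end{itemize}
\end{prop}

We first construct the tails formally. A {\em model} is a regular formal curve
$\FF$, flat over $\C[[t]]$, whose special fiber $F$ is connected, reduced and
nodal, with smooth components. Each component is required to be either complete
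or an {\em end}, that is, an affine line which meets the rest of $F$ in a single
point, on a complete component. There must be at least one end. The intersection
form on the complete components is then negative definite.

\begin{lem}\label{L:extend}
Given $f\colon F\to Y$, there are integers $N_i\geq0$, one for each complete
component $F_i$, with the following property. If $D\geq F$ is a divisor supported
on $F$ and $-D\cdot F_i\geq N_i$ for all $i$, then every extension of $f$ to $D$
extends to $\FF$. The number $N_i$ depends only on $f|_{F_i}$ and $F_i^2$. It is $0$
for a rational $(-2)$-curve contracted by $f$.
\end{lem}

\begin{proof}
Choose $N_i$ so that $H^1(F_i,f^*T_Y\otimes\mathcal N)=0$ for all line bundles
$\mathcal N$ of degree at least $N_i+1+F_i^2$. The obstruction to extending from
$kD$ to $(k+1)D$ lies in $H^1(D,f^*T_Y(-kD))$.

Any divisor $0<D'\leq D$ contains an end, or a complete component $F_i$ with
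$D'\cdot F_i<0$. Remove such components one at a time, starting from $D$. This
filters $f^*T_Y(-kD)$. The graded pieces are sheaves on ends, and the sheaves
$f^*T_Y(-kD-D'+F_i)|_{F_i}$. None of them has any $H^1$.
\end{proof}

\begin{lem}\label{L:attach}
Let $\FF$ be a model, and $f\colon\FF\to Y$ a morphism constant on the ends. Let
$C\to Y$ be a morphism from a smooth projective curve, and let $c_1,\dots,c_r\in C$
be distinct points mapping to the images of $r$ given ends. Then there are a
finite cover $C'\to C$ and points $\tilde c_i$ over $c_i$ such that the following
holds for any $s\geq1$ further points of $C'$.

There is a model, with a morphism to $Y$ constant on the ends, whose special fiber
and map are obtained by replacing the $r$ ends by $C'$, attached at the
$\tilde c_i$, adding new ends at the $s$ points, and inserting contracted rational
chains at nodes. We allow $\FF$ to be empty and $r=0$.
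\end{lem}

\begin{proof}
Choose $E\geq0$, supported on the complete components, so that $D=F+E$ satisfies
the inequalities of Lemma \ref{L:extend}. Choose $C'\to C$ so that its
ramification index at each $\tilde c_i$ is at least every multiplicity of $D$. By
formal patching \cite{HS}, replace the $r$ ends by $C'$ without changing the
completion of $\FF$ along the remaining components. Let $F^\flat$ be the new
special fiber, and $D^\flat=F^\flat+E$.

The scheme $D^\flat$ is the union of $C'$ and a subdivisor of $D$. These meet in
finite schemes at the points $\tilde c_i$, on which both maps to $Y$ are constant.
So the maps glue to $D^\flat\to Y$.

Now extract a $b$-th root of $t$ and resolve the nodes. Blow up the $s$ points,
and remove from each exceptional curve a point not on $C'$. We get a model. Let
$D'$ be the pull-back of $D^\flat$ minus $b-1$ times the sum of the new ends. It
contains the special fiber and maps to $D^\flat$, hence to $Y$. The degree of
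$-D'$ is that of $-D$ on the old complete components, and is $0$ on the inserted
$(-2)$-curves. On $C'$ it is $(b-1)s-D^\flat\cdot C'$. For large $b$, Lemma
\ref{L:extend} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:family}]
{\em Step 1: formal tails.} Let $\epsilon_1g_1,\dots,\epsilon_lg_l$ generate $A_i$,
with $\epsilon_j=\pm1$. Represent each $g_j$ by a concatenation of paths on trivial
curves, each path having distinct endpoints. Using Lemma \ref{L:attach}, start
with a curve contracted to the base point of $Y$, with $l+1$ ends. Carry the
$j$-th end along the paths representing $g_j$: at each step, replace it by a cover
of the next trivial curve, with one new end at the endpoint of a lift of the path.
Finally, replace all $l+1$ ends by a contracted curve with a single end.

Let $\FF_i$ be the resulting model and $Z_i$ the union of its complete components.
Define $\chi_i$ on the dual graph of $Z_i$ by giving the $j$-th strand the sign
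$\epsilon_j$, and the last strand the sign $1$. The image of $\pi_1Z_i$ in
$\pm\Gamma$ contains $A_i$ and has the same image in $R^\times$. So it is
square-zero.

{\em Step 2: equations.} Let $K=\C((t))$, and let $W$ be the disjoint union of the
generic fibers of the $\FF_i$. It is a smooth quasi-compact separated rigid curve
without proper components, hence affinoid \cite{FM}. Thus $\mathcal O(W)$ is a
product of Dedekind rings.

Let $M_1\to Y$ be an affine bundle with affine total space (Jouanolou's device).
Let $M_2$ be the total space of $\mathcal O(1,0)$ over the complement of the
diagonal in $\PP^1\times\PP^1$. Put $M=M_1\times M_2\times\mathbb A^N$. This is a
smooth affine variety with $\pi_1M=\Gamma$. The map $W\to Y$ lifts to $M_1$. Every
line bundle on $W$ is a summand of $\mathcal O^2$, and so is the pull-back of
$\omega_{M_2}$ under some map. We can therefore lift $W\to Y$ to a closed
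immersion of $W$ into an affinoid $M'\subset M_K$, defined by bounding the
coordinates, in such a way that $\omega_M|_W\cong\omega_W$.

The conormal module then has trivial determinant, so it is free. Hence $W$ is a
union of components of the zero locus of some $\Theta\in\mathcal O(M')^c$, where
$c=\dim M-1$, and $d\Theta$ has rank $c$ along $W$. Let $\Theta'$ be close to
$\Theta$. By Hensel's lemma, there is a map $W\to M'$ close to the given one with
image in $\{\Theta'=0\}$. It is again a closed immersion, onto a union of
components, and the induced maps $\FF_i\to Y$ are unchanged on the special fibers.
Since $\C[M][t^{\pm1}]$ is dense in $\mathcal O(M')$, we may assume, after
multiplying by a power of $t$, that $\Theta\in\C[M][t]^c$.

{\em Step 3: general position.} Let $\bar M$ be a smooth projective
compactification of $M$ which maps to $Y$ and whose boundary supports an ample
divisor $B$. Then $\pi_1\bar M=\Gamma$. For large $m$, the coefficients of $\Theta$
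lie in $\mathcal V=H^0(\bar M,mB)^c$. Outside codimension $2$, the members of
$\mathcal V$ define smooth curves of genus at least $2$ or irreducible curves with
one node.

For large $N'$ and any $\theta_0,\theta_1\in\mathcal V$, we may replace $\Theta$ by
$\Theta+t^{N'}\theta_1+t^{N'+1}\theta_0$. In the coordinate $u=1/t$, and up to
scaling, this is a polynomial map
$$\mathbb A^1\to\mathcal V,\qquad u\mapsto\theta_0+u\theta_1+u^{N'+1}\Theta(1/u).$$
Take $\theta_0+u\theta_1$ to be a large multiple of a line which defines a Lefschetz
pencil on a smooth complete intersection surface in $\bar M$. Then translate
$\theta_0$ slightly, so that the map avoids the bad set of codimension $2$ and is
transverse to the discriminant. Let $\mathcal C\to\mathbb A^1$ be the resulting
family. Over a large disc it is a small perturbation of the pencil. So
($\mathbf{i}$) follows from the Lefschetz theorems.

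The generic fiber at $t=0$ contains $W$ as an affinoid domain. After a base
change, it has a semistable model containing blow-ups of the $\FF_i$ as open
subschemes \cite{BL}. The node at the end of $\FF_i$ is separating. It cuts off a
subsurface which collapses onto $Z_i$, surjectively on $\pi_1$ and compatibly with
the maps to $Y$. This proves ($\mathbf{ii}$).
\end{proof}

\section{Unit groups as projective groups}\label{S:geometry}

We prove Theorem \ref{T:geometry}. Apply Proposition \ref{P:family} to the
subgroups in hypothesis ($\mathbf{b}$), and mark $\Sigma$ as in Section
\ref{S:braids}. Let $U$ be the variety of triples consisting of a smooth fiber of
$\mathcal C$, a configuration of that many points on it, and a sign character. It
is finite \'etale over the relative configuration space. Pushing a point along a
loop changes a sign character by the dual class of the loop. So $U$ is connected,
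and there is an exact sequence
$$1\to\B_\kappa\to\pi_1U\to\pi_1(\mathbb A^1-\text{critical values})\to1,$$
where $\B_\kappa\subset\B$ is the inverse image of $2H_1(\Sigma,\Z)$. The modules
$H\otimes_\Lambda R$ give a monodromy representation
$$\rho\colon\pi_1U\to\GL_n(R)/\{\pm1\}.$$

Every local loop has finite order under $\rho$. Indeed, $H\otimes_\Lambda R$ is the
anti-invariant part of the homology of the double cover defined by $\kappa$, with
coefficients pulled back from $Y$. After a base change, these double covers have a
semistable model mapping to $Y$. The monodromy is then a multitwist about circles
null-homotopic in $Y$. It acts as $1+\nu$ with $\nu^2=0$, so its cube is trivial.

Let $G$ be the group given by Lemma \ref{L:local}. Half twists, and twists about
discs, are local: let the marked points collide. So the image $S$ of $\B_0$ in $G$
is a quotient of $\Sg$. It is normal in $G$. Let $I\subset\Lambda$ be the ideal of
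Proposition \ref{P:braids}. It is compatible with transport along paths in $U$, so
we may move the base point freely. By \eqref{E:action}, $I$ is contained in the
kernel of $\Lambda\to R\times R^{\op}$.

\medskip\noindent{\em Step 1: the nodal fibers.}
Consider a singular fiber, with local equation $xy=u$ at the node and vanishing
cycle $v$. We lift the meridian of its critical value to two local loops in $U$.

For the first loop, $T$, keep the marked points away from the node and take
$\kappa(v)=1$. Then $\rho(T)^3=1$. For the second, $T'$, place two of the points on
the curve $x=y$, and take the double cover given near the node by $\sqrt{x-y}$. The
mapping class of $T'^2$ is $T_{v'}T_{v''}$, where $v',v''$ are the copies of $v$ on
either side of the two points. As $\kappa(v')=\kappa(v'')=-1$, we have
$\rho(T')^4=1$. Thus $T^3=T'^4=1$ in $G$.

It follows that $\B_\kappa$ maps onto $G$. Hence $G/S$ is a quotient of the
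coinvariants of $2H_1(\Sigma,\Z)$ under the monodromy. These are isomorphic to
$H_1(\Sigma,\Z)$ modulo the vanishing cycles, that is, to the finite group
$H_1(Y,\Z)$. So $S$ has finite index in $G$, and it is the fundamental group of a
smooth projective surface.

Since $v$ is non-separating, we can choose arcs $a,b$ away from it and a
connecting path $\gamma$ which crosses it once. Conjugating $X(a,\gamma,b)$ by $T^3$
shows that $v^3-1\in I$. Conjugating by $T'^4$ shows that $v^4-1\in I$. Hence
$v-1\in I$, and $\Lambda/I$ is a quotient of $\F[\Gamma]$.

\medskip\noindent{\em Step 2: the tails.}
Let $xy=\tau^m$ be the node which cuts off $\Sigma_i$, and let $\delta$ be the
boundary of $\Sigma_i$. Place one marked point in the neck, at $x=\tau^j$. Place
the others on disjoint sections outside the neck and $\Sigma_i$, and let $\kappa$
extend $\chi_i$. After a further base change, this defines a local loop $\lambda$
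with $\rho(\lambda)=1$, and we may assume $0<j<j+2<m$. Replacing $\tau^j$ by
$\tau^{j+2}$ gives another local loop, $\lambda\beta$, where $\beta$ pushes the
point twice around the neck.

Up to inversion, $\beta=T_\delta^2T_{\delta'}^{-2}$, where $\delta'$ is the circle
on the other side of the point. In $\pm\Gamma$ the holonomy of $\delta$ is $1$ and
that of $\delta'$ is $-1$. So, over $\F[\Gamma]$,
\begin{equation}\label{E:tail}
\ip{\beta x-x,y}=\pm\ip{\delta,x}^*\ip{\delta,y}.
\end{equation}
Let $A$ be the image of $\pi_1\Sigma_i$ in $\pm\Gamma$. Represent classes by paths
between marked points. Each passage of $y$ through $\Sigma_i$, along a loop of
holonomy $a\in A$, contributes $1-a$ times a unit to $\ip{\delta,y}$. Every
$a\in A$ arises from a path with a single passage. Hence the elements
\eqref{E:tail} generate the same two-sided ideal as the relations of $A$.

Since $A$ is square-zero, $\rho(\beta)=1$. So $\lambda$ and $\lambda\beta$ both die
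in $G$, and $\beta=1$ in $S$. We may choose the patches outside the neck and
$\Sigma_i$, so that $\delta\in H'$. By Proposition \ref{P:braids}.$\mathbf{ii}$,
the relations of $A_i$ vanish in $\Lambda/I$. Hypothesis ($\mathbf{b}$) now gives
$\Lambda/I=R\times R^{\op}$.

\medskip\noindent{\em Step 3: conclusion.}
By Propositions \ref{P:braids}.$\mathbf{iii}$ and \ref{P:admissible}, there is a
surjection $\psi\colon\GL_n(R)\to S$ such that $\rho\circ\psi$ is the projection. So
$\ker\psi\subseteq\{\pm1\}$, and it remains to show that $\psi(-1)=1$.

Our double cover of $\Sigma$ is $\sqrt s$ for a section $s$ of the square of a line
bundle. This square is very ample, as there are many marked points. Its sections
with simple zeros form the complement of a hypersurface in a vector space. This
complement maps to $U$ and carries a family of double covers, so on it $\rho$
lifts to $\GL_n(R)$. Its fundamental group is generated by meridians. A meridian
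maps to a half twist $\sigma$, and acts by a transvection $\tilde\sigma$. We have
$\psi(\tilde\sigma)=\sigma$, since both have order $3$ and they differ by a central
element of order at most $2$. The loop $\theta\mapsto e^{i\theta}s$ is constant in
$U$ and acts by $-1$. Writing it as a word in meridians, we find $\psi(-1)=1$.
Hence $S\cong R^\times/\{\pm1\}$. \qed

\section{Construction of the ring}\label{S:ring}

We prove Theorem \ref{T:ring}. The ring will be a crossed product of $C(X,L)$ by a
hyperbolic quotient $Q$ of $\Gamma$, where $X$ is a space of labelled
horofunctions. The main point is to make the kernel of $\Gamma\to Q$ map onto all
the units of $C(X,L)$.

\subsection{The surface and a hyperbolic quotient}
Let $Y$ be the surface of Bauer and Catanese \cite{BC}. It is a compact quotient
of the complex $2$-ball with $b_1(Y)=0$. It is also a $(\Z/5)^2$-cover of the
quintic del Pezzo surface, branched along the ten lines. The ramification curves
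$C_1,\dots,C_{10}$ are fixed by automorphisms, so they are totally geodesic. Their
union is ample, so its fundamental group maps onto $\Gamma=\pi_1Y$. Put
$\Gamma_i=\pi_1C_i$.

\begin{lem}\label{L:Q}
There are subgroups $N_i\subset\Gamma_i$ of finite index and elements
$r,z\in\Gamma$ with the following properties. Let $N$ be the normal closure of $r$
and the $N_i$, and $Q=\Gamma/N$.
\begin{itemize}
\item[$\mathbf{i.}$] $Q$ is non-elementary hyperbolic, and hyperbolic relative to
the infinite cyclic group $\ip z$. It has a torsion-free normal subgroup $Q'$ of
finite index.
\item[$\mathbf{ii.}$] For each $m\in Q$ there is a homomorphism $k_m\colon N\to\Z$
which kills the conjugates of the $N_i$, such that $k_m(grg^{-1})$ is $1$ if $g$
maps to $m$ and is $0$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
The group $\Gamma$ is torsion-free hyperbolic. The $\Gamma_i$ are quasiconvex, and
they form a malnormal family because two boundary points determine a complex
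line. So $\Gamma$ is hyperbolic relative to them. We may add to this family a
finitely generated non-abelian free group $\Gamma_0$ and an infinite cyclic group
$\ip z$ \cite{MOY,DGO}.

We use the following facts on Dehn filling. They hold when we kill normal
subgroups $N_i$ of the peripheral groups $\Gamma_i$ which avoid a certain finite
subset of $\Gamma-\{1\}$. The quotient $Q$ is hyperbolic relative to the groups
$\Gamma_i/N_i$ \cite{O2}. Its torsion elements are conjugate into these groups
\cite{DGO,AGM}. The kernel is a free product of conjugates of the $N_i$, one for
each coset of $\Gamma_i/N_i$ in $Q$ \cite{Su}.

Let $\Gamma'$ be a normal subgroup of finite index avoiding the finite set. Take
$N_i=\Gamma_i\cap\Gamma'$ for $i\geq1$, and the trivial subgroup of $\ip z$. Let
$r\in\Gamma_0\cap\Gamma'$ be a $C'(1/6)$ word which is not a proper power, and
$N_0$ its normal closure in $\Gamma_0$. Then $\Gamma_0/N_0$ is torsion-free
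hyperbolic. This gives ($\mathbf{i}$), with $Q'=\Gamma'/N$. By Lyndon's identity
theorem, the abelianization of $N_0$ is the free $\Z[\Gamma_0/N_0]$-module on $r$.
This gives ($\mathbf{ii}$).
\end{proof}

\subsection{Lines, sites and holes}
Take a finite symmetric generating set of $\Gamma$ containing $z$, and form the
Cayley graph of $Q$. Give the $z$-edges length $1$ and all other edges a large
integer length $w$. A {\em line} is a coset $b\ip z$ with its $z$-edges. We write
$B(v,\varrho)$ for the ball of radius $\varrho$ about $v$.

\begin{lem}\label{L:lines}
Lines are geodesics. For every $D$ there is $K$ such that a geodesic passing
within $D$ of $bz^i$ and of $bz^j$, where $j-i\geq2K$, contains the segment from
$bz^{i+K}$ to $bz^{j-K}$.
\end{lem}

\begin{proof}
An {\em excursion} is a path from $bz^i$ to $bz^j$, other than a $z$-edge, which
meets the line only in its endpoints. If it has $m$ edges other than $z$-edges,
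then $|i-j|\leq Cm$ for a constant $C$, by relative hyperbolicity
\cite[Lemma 2.27]{O1}. For $w\geq2C$ its length is therefore at least $2|i-j|$.

Hence a path from $bz^i$ to $bz^j$ of length at most $|i-j|+4D$ spends at most $8D$
on excursions. Apply this to a piece of the given geodesic, completed by two paths
of length at most $D$. The geodesic meets the line near both ends, and in between
it makes no excursion.
\end{proof}

Fix a vertex $o$ and put $h(v)=d(o,v)$. Order the generators, with $z^{-1}$ first.
The {\em parent} of $v$ is $vs$, where $s$ is the first generator which starts a
geodesic from $v$ to $o$. This defines a spanning tree. The tree path from $v$ to
$o$ is the {\em ray} of $v$.

By Lemma \ref{L:lines}, along any line $h$ increases with slope $1$ away from the
point nearest to $o$, outside a bounded segment. So each line has a first vertex
$b$ with $h(bz^j)=h(b)+j$ for all $j\geq0$. We call $b$ a {\em site}. Whether a
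vertex is a site can be read from the increments of $h$ on a bounded neighborhood.
The half-line beyond a site lies in the tree.

A geodesic cannot stay close to two lines for long, since it would have to lie in
both. This has two consequences. First, every vertex $v$ is within a bounded
distance $D_0$ of a site: of two lines near $v$, one has its nearest point to $o$
near $v$. Second, the vertices $bz^{jK}$, with $b$ a site and $j\geq1$, are as far
apart as we like if $K$ is large.

Loops in the graph give conjugacy classes in $N$, so $k_m$ is defined on
$1$-cycles. It vanishes on loops of bounded length far from $m$. For a path $p$,
let $k_m(p)$ be its value on the cycle formed by $p$ and the rays of its
endpoints. This is additive in $p$ and zero on tree edges. Let $q(p)$ be the
vertex where the two rays merge. Fix a constant $\ell$ which exceeds the lengths
of $r$, of generators of the $N_i$ and of defining relators of $\Gamma$, and the
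distance at which the rays of adjacent vertices fellow travel.

\begin{lem}\label{L:walls}
Let $K$ be large, and consider only vertices $m=bz^{jK}$ with $b$ a site and
$j\geq1$. Let $p$ be a path of length at most $\ell$. Then at most one such $m$ has
$k_m\neq0$ on some subpath $p'$ of $p$. In that case $d(m,q(p'))$ and $|k_m(p')|$
are bounded.
\end{lem}

\begin{proof}
The constants $D_i$ below depend on $\ell$ but not on $K$. By hyperbolicity, the
cycle of $p'$ is a sum of loops of bounded length, spaced along the rays up to
$q(p')$. So $|k_m(p')|$ is bounded, and if it is non-zero then $m$ is within $D_1$
of this part of the rays. Thus $h(q(p'))\leq h(m)+D_1$. Moreover, the rays of all
vertices of $p$ pass near $m$. They then stay close to the ray of $m$, which
follows a line for at least $K$ steps. By Lemma \ref{L:lines} they all contain the
vertex $mz^{-D_2}$. Hence $h(q(p''))\geq h(m)-D_2$ for every subpath $p''$. This
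bounds $d(m,q(p'))$.

If also $k_{m'}(p'')\neq0$, these inequalities give $|h(m)-h(m')|\leq D_1+D_2$. As
$m$ and $m'$ are near the same ray, $d(m,m')\leq D_3$. For large $K$ this forces
$m=m'$.
\end{proof}

Fix such a $K$, and an integer $J$ large compared with $w$ and the hyperbolicity
constant. The {\em geometric data} at a vertex $v$ are the increments
$h(vs)-h(v)$, the residue of $h(v)$ modulo $J$, and the class of $v$ in $Q/Q'$.

Put $P=L^\times$ and $\bar P=P/\{\pm1\}$. By Proposition \ref{P:admissible}, $P$ is
finitely generated and perfect, and $\bar P$ is simple. It has elements of
arbitrarily large finite order. Let $p_1,\dots,p_l$ generate $P$. For each site
$b$, we call the vertices $bz^{jK}$, $1\leq j\leq l+1$, {\em holes}, and we give them
labels in $P$. For $j\leq l$ the label is $p_j$. The last label is a code for the
geometric data on $B(b,D_0)$. There are finitely many codes. We choose them so that
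their orders in $\bar P$ are finite, and differ from each other, from $1$, and
from those of the $p_j$.

For an oriented edge $e$, put $\omega(e)=\mathrm{label}(m)^{k_m(e)}$ if there is a
hole $m$ with $k_m(e)\neq0$, and $\omega(e)=1$ otherwise. Extend $\omega$
multiplicatively to paths. By Lemma \ref{L:walls}, it takes finitely many values
on edges, and the same formula holds for all paths of length at most $\ell$. So:
\begin{itemize}
\item[$(\dagger)$] $\omega$ is trivial on the relators of $\Gamma$ and on the $N_i$,
read from any vertex. On the loop $r$ read from $m$, it is the label of $m$ if $m$
is a hole, and trivial otherwise.
\end{itemize}

\subsection{The crossed product}
The geometric data and $\omega$ form a labelling of $Q$ by a finite alphabet. Let
$\tilde X$ be a minimal closed invariant subset of the closure of its $Q$-orbit.
By minimality, the pattern at $o$ does not occur in $\tilde X$. Each
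$x\in\tilde X$ has rays, sites, holes and a function $\omega$ satisfying
$(\dagger)$, since all of these are locally determined.

The {\em visible data} at $v$ are the geometric data, together with, if $v$ is a
site, the values of $\omega$ in $\bar P$ on the paths of length at most $2D_0+w$
from $v$ to sites. They determine $\omega$ in $\bar P$ on every path between sites.
Let $X$ be the minimal subshift obtained from $\tilde X$ by keeping only the
visible data.

For $x\in\tilde X$, choose a short path $\gamma_x$ from $1$ to a site, depending only
on the geometric data near $1$. For $g\in\Gamma$, let $c_g(x)\in P$ be the value of
$\omega$ on the path which runs back along $\gamma_x$, then along a word for $g$,
and then along $g\gamma_{g^{-1}x}$. By $(\dagger)$ this is a cocycle. We obtain a
homomorphism
$$\varphi\colon\Gamma\to\big(C(\tilde X,L)\rtimes Q\big)^\times,\qquad
\varphi(g)=c_g\,\bar g,$$
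where $\bar g$ is the image of $g$ in $Q$. Let $R$ be the span of
$\varphi(\Gamma)$. As $\varphi$ kills the $N_i$, suitable \'etale covers of the
$C_i$ are trivial curves. So {\em $\varphi$ is chained}.

\begin{lem}\label{L:onto}
We have $\varphi(N)=C(X,P)$.
\end{lem}

\begin{proof}
For a conjugate $g$ of $r$, the value $c_g(x)$ is $1$, or a label conjugated by the
value of $\omega$ on a path between sites. So $\varphi(N)\subseteq C(X,P)$.
Evaluation at $x\in X$ gives a homomorphism $\varphi_x\colon N\to\bar P$. It is
onto, because the loop which runs from a site along its line to the $j$-th hole,
around $r$, and back has value $p_j$.

Suppose that $\varphi_y=\alpha\circ\varphi_x$ for an automorphism $\alpha$. The
orders of the images of the conjugates of $r$ determine the positions and values
of the codes. So $x$ and $y$ have the same geometric data. The loops just
described show that $\alpha$ fixes the $p_j$, so $\alpha=1$. Conjugating such loops
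by a path between sites, we see that $\omega$ has the same value in $\bar P$ on this
path for $x$ and $y$. So $x=y$. By Goursat's lemma, $(\varphi_x,\varphi_y)$ maps
onto $\bar P\times\bar P$ whenever $x\neq y$.

Let $f\in C(X,\bar P)$. There are a clopen partition $X=\coprod X_i$ and elements
$g_i\in N$ with $\varphi(g_i)=f$ on $X_i$. By compactness, enlarge $\{g_i\}$ to a
finite set which generates $\bar P$ at each point, and $\bar P\times\bar P$ at each
pair of points in different $X_i$. It generates a subdirect product of finitely
many copies of the simple group $\bar P$, that is, a product of diagonals. Each
diagonal is supported in one $X_i$. So this subgroup contains $f$. Thus
$\varphi(N)$ maps onto $C(X,\bar P)$, and the lemma follows since $C(X,P)$ is
perfect.
\end{proof}

Put $\mathcal A=C(X,L)$. By the lemma, $R$ is the direct sum of the modules
$\mathcal A\varphi(g)$, where $g$ runs through representatives of $Q$. The image of
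$c_g$ in $\bar P$ is a function on $X$. Dividing $\varphi(g)$ by a lift of this
function to $C(X,P)$, we get a unit $u_{\bar g}$ which commutes with $L$. Hence
$$R=R_0\otimes L,\qquad R_0=\bigoplus_{g\in Q}C(X)u_g,\qquad
u_gu_{g'}\in C(X,\pm1)\,u_{gg'},\qquad u_1=1.$$

\begin{prop}\label{P:R}
The ring $R$ is admissible and has center $\F$.
\end{prop}

\begin{proof}
No $g\neq1$ in $Q$ fixes a non-empty open subset of $X$ pointwise. For $g\notin Q'$
this is clear, since $X$ maps to $Q/Q'$. Otherwise $g$ has just two fixed points on
$\partial Q$. The rays give an equivariant map $X\to\partial Q$. By minimality its
image would be finite, which is impossible.

So for any $a=\sum a_gu_g$ with $a_g\in\mathcal A$ and $a_1\neq0$, there is a
non-empty clopen set $V$ with $1_Va1_V=1_V\xi$ for some $0\neq\xi\in L$. Hence for
every $a\neq0$ some product $xay$ equals $1_V$. By minimality,
$X=\coprod g_iV_i$ for finitely many clopen $V_i\subseteq V$. Choose $t_i\in L$ with
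$t_i^*t_j=\delta_{ij}$. Then
$$\Big(\sum u_{g_i}1_{V_i}t_i^*\Big)\,1_V\,\Big(\sum t_j1_{V_j}u_{g_j}^{-1}\Big)=1.$$
So $R$ is purely infinite simple. A central element commutes with $C(X)$, so it
lies in $\mathcal A$. It commutes with $L$ and is $Q$-invariant, so it lies in $\F$.

Let $X'$ be a fiber of $X\to Q/Q'$, and $\mathcal A'=C(X',L)$. Then $R$ is a matrix
ring over a crossed product of $\mathcal A'$ by $Q'$. The ring $L$ is regular
supercoherent and has no $K$-theory \cite{ABC,AC}. The same holds for
$\mathcal A'$, a filtered union of finite products of copies of $L$ along flat
inclusions. By Waldhausen's theorem \cite{Wal}, twisted Laurent rings over
$\mathcal A'$ have no Nil terms, and so no $K$-theory either. Finally, hyperbolic
groups satisfy the Farrell--Jones conjecture with coefficients \cite{BLR}, which
covers crossed products \cite{BR}. It implies that the $K$-theory of a crossed
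product vanishes if it does so for all virtually cyclic subgroups. In $Q'$ these
are trivial or infinite cyclic. Hence $K_*(R)=0$.
\end{proof}

\subsection{Finite presentation}
For $x\in X$, the {\em level} $\lceil h(v)/J\rceil$ is defined up to an additive
constant. Let $a_x(v)$ be the first vertex on the ray of $v$ whose level is two
less than that of $v$. Its distance from $v$ is between $J$ and $2J+w$. The next
lemma is a form of the finiteness of cone types \cite{Ca}.

\begin{lem}\label{L:cone}
Let $\varrho$ be large. If $x,y\in X$ have $a_x(1)=a_y(1)=a$ and agree on
$B(a,\varrho)$, then they agree on $B(1,\varrho+1)$.
\end{lem}

\begin{proof}
Put $\Omega=\{v : d(v,a)\geq d(v,1)\}$. We claim that, for some $D$, the restriction
of $\tilde x\in\tilde X$ to $B(1,D)$ determines the visible data on $\Omega$.

The vertex $a$ lies on the ray of $1$, and $J$ is large. So the ray of a vertex near
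$\Omega$ passes through a fixed ball $B_0$ about $1$. Call {\em known} the vertices
within a suitable bounded distance of the parts of these rays up to $B_0$. Their
rays pass through a fixed ball $B_1$. Thus
$h(v)=\min_{v'\in B_1}\big(h(v')+d(v',v)\big)$ for known $v$. So the geometric
data, holes and labels are determined there.

Let $e$ be an edge near $\Omega$. Join the rays of its endpoints near $B_0$ by a
path $p$ of length at most $\ell$. If the rays merge before $B_0$, or within
distance $D/2$ of $1$, then $\omega(e)$ is determined by its definition.
Otherwise, by Lemma \ref{L:walls}, a hole $m$ with $k_m(e)\neq0$ or $k_m(p)\neq0$
lies near the merging point. It is then far from the loop bounded by $e$, $p$ and
the rays. So $k_m(e)=k_m(p)$, and $\omega(e)=\omega(p)$. This proves the claim.

Hence there are only finitely many possibilities for the visible data on $\Omega$.
They are distinguished by their restrictions to some fixed ball. For large
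$\varrho$, therefore, $x$ and $y$ agree on $\Omega$. The rest of $B(1,\varrho+1)$
lies in $B(a,\varrho)$.
\end{proof}

\begin{prop}\label{P:fp}
The ring $R$ is finitely presented.
\end{prop}

\begin{proof}
It suffices to treat $R_0$. Let $C_\varrho\subset C(X)$ be the finite algebra of
functions depending only on $B(1,\varrho)$. Let $e_a$ be the characteristic
function of $\{x : a_x(1)=a\}$. Lemma \ref{L:cone} says that
$a^{-1}\cdot(e_aC_{\varrho+1})\subseteq C_\varrho$ for large $\varrho$.

Say that two vertices are {\em close in $x$} if their levels differ by at most $1$
and their distance is at most $2J$. Adjacent vertices are close. If $v,v'$ are
close, so are $a_x(v),a_x(v')$. Indeed, both vertices have moved at least $J$
along their rays, and the values of $h$ now differ by at most $J+w$, so the claim
follows from hyperbolicity.

Fix a large ball in $Q$, and then a large $\varrho$. Let $R_1$ be the ring
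generated by the algebra $C_\varrho$ and by symbols $u_g$, for $g$ in the ball. We
impose the relations of $R_0$ which express $u_gu_{g'}$ through $u_{gg'}$ within
the ball. We also impose $u_1=1$, and $u_gfu_g^{-1}=g\cdot f$ whenever $f$ and
$g\cdot f$ lie in $C_\varrho$. This is a finite presentation.

Extend the map $\theta\colon C_\varrho\to R_1$ to $C_{\varrho+j}$, by induction on
$j$, through
\begin{equation}\label{E:theta}
\theta(f)=\sum_a u_a\,\theta\big(a^{-1}\cdot(e_af)\big)\,u_a^{-1}.
\end{equation}
The formula holds on $C_\varrho$, so the extensions are compatible. The summands
lie in the orthogonal corners $e_aR_1e_a$. So $\theta\colon C(X)\to R_1$ is a ring
homomorphism.

We claim that $u_g\theta(f)u_g^{-1}=\theta(g\cdot f)$ if $1$ and $g$ are close
throughout the support of $g\cdot f$. Use induction on the least $j\geq0$ with
$f,\,g\cdot f\in C_{\varrho+j}$. The case $j=0$ is a relation. In general we may
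decompose $f$ so that $f=e_{a'}f$ and $g\cdot f=e_a(g\cdot f)$. Put
$f'=a'^{-1}\cdot f$ and $g'=a^{-1}ga'$. By \eqref{E:theta}, the claim for $(g,f)$
follows from the claim for $(g',f')$. But $f'$ and $g'\cdot f'$ lie in
$C_{\varrho+j-1}$, and $1,g'$ are close on the support of $g'\cdot f'$. This proves
the claim.

In particular the claim holds for all $f$ when $g$ is a generator. The defining
relations of $Q$ hold in $R_1$ up to units of $C_\varrho$. Hence $R_1$ is the sum of
the modules $\theta(C(X))u$, with one word $u$ for each element of $Q$. So
$R_1\to R_0$ is an isomorphism.
\end{proof}

\subsection{The relations}
Let $\mathcal R$ be the quotient of $\F[\Gamma]$ by the relations of {\em all}
square-zero subgroups. It maps to $R\times R^{\op}$.

\begin{prop}\label{P:relations}
The map $\mathcal R\to R\times R^{\op}$ is an isomorphism.
\end{prop}

\begin{proof}
Write $\mathcal A=M_6(\mathcal A_0)$. By Proposition \ref{P:admissible}, applied to
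$L$, the group $\mathcal A^\times=C(X,P)$ is generated by elementary matrices.

Let $g\in\pm\Gamma$ have $\varphi(g)=1$. The $g'\in\pm\Gamma$ with $(1-g)(1-g')=0$
in $\mathcal R$ form a subgroup. It contains every $g'$ for which $\varphi(g')$ is
$1$ or an elementary matrix, since $g$ and $g'$ then generate a square-zero
subgroup. By Lemma \ref{L:onto}, it therefore contains
$\varphi^{-1}(\mathcal A^\times)$, and in particular $-1$. So $g=1$ in $\mathcal R$.
Thus $\mathcal R$ contains the group $\varphi(\pm\Gamma)$, and
$-1\in\mathcal A^\times$ is the scalar $-1$.

We now argue as in \cite{JR}. Put $X_{ij}(a)=x_{ij}(a)-1\in\mathcal R$. For $j\neq k$
and $i\neq l$ we have the relation $X_{ij}(a)X_{kl}(b)=0$. So $X_{ij}$ is additive,
and for distinct $i,j,k$ the Steinberg relations give
$$X_{ik}(ab)=X_{ij}(a)X_{jk}(b)-X_{jk}(b)X_{ij}(a).$$
For distinct $i,j,k,l$ it follows that
$$X_{ij}(a)X_{jk}(bc)=X_{ij}(a)X_{jl}(b)X_{lk}(c)=X_{il}(ab)X_{lk}(c).$$
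Hence $X^+_{ik}(ab)=X_{ij}(a)X_{jk}(b)$ depends only on $i$, $k$ and $ab$. The same
holds for $X^-_{ik}(ab)=X_{jk}(b)X_{ij}(a)$. Taking a new middle index each time, we
see that the $X^+_{ik}(a)$ multiply like the matrices $ae_{ik}$, once we put
$X^+_{ii}(a)=X^+_{ij}(a)X^+_{ji}(1)$. Similarly, the $X^-_{ik}(a)$ multiply in the
opposite order, and mixed products vanish.

We get a homomorphism $\F\times\mathcal A\times\mathcal A^{\op}\to\mathcal R$. As
$X_{ik}=X^+_{ik}-X^-_{ik}$, it sends $(1,g,g^{-1})$ to $g$ for elementary $g$, and
so for all $g\in\mathcal A^\times$. Taking $g=-1$ shows that it kills the factor
$\F$. So the span of $N$ in $\mathcal R$ maps isomorphically onto
$\mathcal A\times\mathcal A^{\op}$. Finally, $\mathcal R$ is the sum of the
translates of this span by representatives of $Q$, and $R\times R^{\op}$ is the
direct sum of their images.
\end{proof}

By Proposition \ref{P:fp}, the ring $R\times R^{\op}$ is finitely presented. So
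finitely many square-zero subgroups suffice in Proposition \ref{P:relations}.
Together with Proposition \ref{P:R}, this proves Theorem \ref{T:ring}.

\section{Appendix: Steinberg groups}

Lemma \ref{L:blocks} is a form of Morita invariance; compare \cite{Vo}.

\begin{proof}[Proof of Lemma \ref{L:blocks}]
For indices $a,b$ in different blocks, let $y_{ab}(r)$ be the image of the matrix
$re_{ab}$. Let $a\neq b$ lie in one block, and $c,d$ in two further blocks. Put
$x=y_{ad}(r)$, $y=y_{dc}(s)$, $z=y_{cb}(t)$. Then $x$ commutes with $z$, and $[y,z]$
commutes with $[x,y]$ and $z$. Hence $[x,[y,z]]=[[x,y],z]$. It follows that
$y_{ab}(r):=[y_{ac}(r),y_{cb}(1)]$ does not depend on $c$.

Given $a\neq b$ and $c\neq d$, choose $e$ in a block containing none of these
indices. The element $y_{ab}(r)$ is a word in generators not involving that block.
So it acts by the corresponding elementary matrix on the abelian group generated
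by the $y_{\bullet e}$, and on the one generated by the $y_{e\bullet}$. For
$a\neq d$ it therefore conjugates $y_{cd}(s)=[y_{ce}(s),y_{ed}(1)]$ to
$$[y_{ae}(\delta_{bc}rs)\,y_{ce}(s),\,y_{ed}(1)]=y_{cd}(s)\,y_{ad}(\delta_{bc}rs).$$
This gives the commutator relations. Expanding
$[y_{ae}(r)y_{ae}(r'),y_{eb}(1)]$ in the same way gives additivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:admissible}]
We use these facts on a purely infinite simple ring \cite{AGP}. Non-zero finitely
generated projective modules are classified by $K_0$. Invertible matrices are
products of elementary and diagonal ones. The group $K_1$ is the abelianization of
the unit group. For admissible $R$, therefore, all non-zero finitely generated
projective modules are isomorphic, and $E_n(R)=\GL_n(R)\cong R^\times$ for $n\geq3$.
The ring $R$ is a simple exchange ring \cite{Ara}. By \cite{Pr}, a normal subgroup
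of $\GL_n(R)$ is then central or contains $E_n(R)$. It remains to show that
$\St_n(R)\to\GL_n(R)$ is injective.

Since $K_2(R)=0$, any element in the kernel of $\St_{n-1}(R)\to\GL_{n-1}(R)$ dies
in some $\St_{n'}(R)$. Lemma \ref{L:blocks} and an isomorphism
$R^{n'-n+1}\cong R$ give a map $\St_{n'}(R)\to\St_n(R)$ compatible with
$\St_{n-1}(R)$. So the subgroup of $\St_n(R)$ on any $n-1$ coordinates is
$\GL_{n-1}(R)$.

Let $v_1,\dots,v_n$ be the standard basis. It follows that the subgroup $G_1$
generated by the $x_{ij}(r)$ with $j\neq1$ maps isomorphically onto the stabilizer
of $v_1$. The subgroup $G_2$ generated by those with $j\neq1,2$ maps onto the
stabilizer of $(v_1,v_2)$. Also, the permutations of the first $n-1$ coordinates
lift to $\St_n(R)$, and they permute the generators in the obvious way.

A {\em frame} is a basis of a proper direct summand of $R^n$. Let $\mathcal K$ be
the complex of frames with at most three elements. The group $\GL_n(R)$ is
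transitive on ordered frames of each size. Let $\tilde{\mathcal K}$ be the graph
with vertex set $\St_n(R)/G_1$, whose edges are the translates of
$\{G_1,(12)G_1\}$. It is connected, since $G_1$ and $(12)$ generate $\St_n(R)$. It
covers the $1$-skeleton of $\mathcal K$, since $G_2$ fixes both ends of this edge.
Triangles lift to triangles, namely to the translates of
$\{G_1,(12)G_1,(13)G_1\}$. So if $\mathcal K$ is simply connected, then the kernel
lies in $G_1$ and is trivial.

We show that any finite set of frames can be extended by one common vector, which
suffices. Let $q_i\colon R^n\to R$ be a surjection whose kernel is the span of the
$i$-th frame, and choose $w_i$ with $q_i(w_i)=1$. For large $m$, all the $q_i(w_j)$
are $R_0$-combinations of monomials $s_\alpha s_\beta^*$ with words $\alpha,\beta$
shorter than $m$. Put $t_j=s_0^ms_1s_0^js_1$. Then $t_i^*q_i(w_j)t_j=0$ for
$i\neq j$. So $w=\sum w_jt_j$ has $t_i^*q_i(w)=1$ for all $i$. Hence $q_i(ws_0)$ is
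left invertible but not invertible, and $ws_0$ extends every frame.
\end{proof}

\end{document}
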